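# Gross–Pitaevskii and Bogoliubov dynamics for hard spheres, uniformly in time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ bosons in $\mathbb R^3$ in the Gross–Pitaevskii scaling, for an arbitrary radial repulsive interaction of finite range, including hard spheres. We derive the time-dependent Gross–Pitaevskii equation with the optimal bound $O(1/N)$ on the condensate depletion. We also prove that the wave function is approximated in norm by the pair-excitation dynamics proposed by Wu. Both results hold uniformly for $t\in\mathbb R$, without a smallness assumption.

## 1. Introduction

### 1.1 Setting

Let $V:\mathbb R^3\to[0,\infty]$ be measurable, radial and compactly supported, with scattering length $\mathfrak a$. No integrability is assumed. Hard spheres correspond to $V=\infty$ on a ball and $V=0$ outside it. Put $V_N=N^2V(N\cdot)$ and

$$Q_N(\Psi)=\int|\nabla\Psi|^2+\sum_{i<j}\int V_N(x_i-x_j)|\Psi|^2 .$$

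This form is closed on $\mathcal Q_N=\{\Psi\in H^1(\mathbb R^{3N}):Q_N(\Psi)<\infty\}$. It defines a self-adjoint operator $H_N$ on the $L^2$ closure of $\mathcal Q_N$. Let $\Pi$ be the projection onto that closure. For hard spheres, $H_N$ is the Dirichlet Laplacian on non-overlapping configurations.

Fix a normalized Schwartz function $\varphi_0$, and let $\varphi_t$ solve the Gross–Pitaevskii (GP) equation

$$i\partial_t\varphi=h\varphi,\qquad h=-\Delta+\kappa\rho,\quad \rho=|\varphi|^2,\quad \kappa=8\pi\mathfrak a .$$

The energy $E(\varphi)=\int|\nabla\varphi|^2+4\pi\mathfrak a\rho^2$ is conserved. Write $p=|\varphi\rangle\langle\varphi|$ and $q=1-p$. Inner products are antilinear in the first slot.

### 1.2 Previous results

Extending work of Lee, Huang and Yang, Wu [1] proposed in 1961 that a gas of hard spheres is described by a condensate together with a pair-excitation kernel. Grillakis, Machedon and Margetis [2] turned this idea into a norm approximation for mean-field interactions. Norm approximations were then obtained for increasingly singular scalings below the GP scaling [3–6]. In the mean-field regime, a uniform-in-time result is due to Nam, Rademacher and Soffer [7].

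In the GP scaling, the GP equation was derived by Erdős, Schlein and Yau [8], Pickl [9], and Benedikter, de Oliveira and Schlein [10]. The strongest results I know are the following. All three assume $V\in L^3$.

* Brennecke and Schlein [11] prove the optimal depletion bound, with a constant that is double exponential in time.
* Caraci, Oldenburg and Schlein [12] prove a norm approximation for correlated initial data, with error $Ce^{ce^{c|t|}}N^{-1/8}$.
* Chong, Lee and Sun [13] prove uniform-in-time convergence of reduced densities, at rate $N^{-1/2}$, for data close to squeezed coherent states. With a weaker rate, they also allow a bounded $V$ multiplied by a coupling of order $\log N$.

For hard spheres there are results on ground states, such as [14,15]. To my knowledge, neither the time-dependent GP equation nor a norm approximation of the dynamics has been proved for hard spheres, even for short times. The uniformity in time in Theorem B also appears to be new for smooth $V$.

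### 1.3 Results

Let $\gamma_t$ be the one-particle density matrix of $\Psi_t=e^{-itH_N}\Psi_0$, normalized to trace one.

**Theorem A (condensation).** There is $C=C(V,\varphi_0)$ such that, for every $N$ and every normalized symmetric $\Psi_0\in\mathcal Q_N$,

$$\sup_{t\in\mathbb R}\big(1-\langle\varphi_t,\gamma_t\varphi_t\rangle\big)\le C\Big(\big\|\gamma_0-|\varphi_0\rangle\langle\varphi_0|\big\|_{\rm op}+\Big[\frac{Q_N(\Psi_0)}N-E(\varphi_0)\Big]_++\frac1N\Big).$$

Section 7 constructs data for which the right side is $O(1/N)$, and shows that this order is optimal. The right side also tends to zero for the ground state of a harmonically trapped gas, with $\varphi_0$ the GP minimizer. This follows from the convergence of the energy and of $\gamma_0$ proved in [14,15], and lower semicontinuity of the trap energy. Thus Theorem A describes the release of a trapped hard-sphere condensate.

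Let $\mathfrak F$ be the bosonic Fock space over $L^2(\mathbb R^3)$, with vacuum $\Omega$ and number operator $\mathcal N$. Let $\mathfrak F_t\subset\mathfrak F$ be the Fock space over $\varphi_t^\perp$. The excitation map of [16] is the isometry

$$U_{N,t}:\ \sum_{n=0}^N\varphi_t^{\otimes(N-n)}\otimes_s\psi_n\longmapsto(\psi_0,\dots,\psi_N,0,\dots)\in\mathfrak F_t .$$

Let $S_t$ be the real-linear flow on $L^2$ of the linearized GP equation

$$i\partial_tu=hu+\kappa q\big(\rho\,qu+\varphi^2\,\overline{qu}\big).\tag{1}$$

It preserves $\operatorname{Im}\langle\cdot,\cdot\rangle$ and maps $\varphi_0^\perp$ onto $\varphi_t^\perp$. Write $\mathbf W(u)=e^{a^*(u)-a(u)}$.

**Theorem B (norm approximation).** For each $t$ there is a unitary $\mathbb U_t:\mathfrak F_0\to\mathfrak F_t$, unique up to a phase, with $\mathbb U_t\mathbf W(u)=\mathbf W(S_tu)\mathbb U_t$ for all $u\perp\varphi_0$. Moreover, there are real numbers $\vartheta_N(t)$ such that, whenever $\Psi_N\in L^2_{\rm sym}(\mathbb R^{3N})$ and $U_{N,0}\Psi_N\to\Phi$ in $\mathfrak F_0$,

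$$\lim_{N\to\infty}\ \sup_{t\in\mathbb R}\big\|U_{N,t}e^{-itH_N}\Pi\Psi_N-e^{i\vartheta_N(t)}\mathbb U_t\Phi\big\|=0 .$$

No energy bound or initial correlation structure is required. In particular, the theorem applies to $\Psi_N=\varphi_0^{\otimes N}$, the fixed-$N$ analogue of the data in [2].

In that case the approximation is Wu's ansatz. Split $S_t=S_t'+S_t''$ into its linear and antilinear parts, and put $K_t=S''_t(S'_t)^{-1}$. The vector $\mathbb U_t\Omega$ is annihilated by $a(u)-a^*(K_tu)$. By the standard theory of Bogoliubov transformations [17], $K_t$ has a symmetric $L^2$ kernel and

$$\mathbb U_t\Omega=c_t\exp\Big(\tfrac12\iint K_t(x,y)a_x^*a_y^*\Big)\Omega .$$

Differentiating the definition of $K_t$ gives, in the weak sense, the pair-excitation equation with contact interaction:

$$i\partial_tK=(h'_x+h'_y)K+M+K\overline MK,\qquad K_0=0,$$

where $h'=h+\kappa q\rho q$ and $M=(q\otimes q)\,\kappa\varphi(x)^2\delta(x-y)$.

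Theorem B gives no rate and does not compute the phase. For $V\in L^3$, [12] does both for its class of data.

### 1.4 Method

For a hard core, the usual expansion of the Hamiltonian in creation and annihilation operators is unavailable, because $p_1\Psi$ has infinite energy. We proceed in three steps.

1. Completing a square controls $\Psi$ in $H^1$ after an explicit correlation term is subtracted (§3). The subtraction is modelled on the variables of Brooks [18] and Brennecke–Brooks–Caraci–Oldenburg [19].
2. We test the Schrödinger equation against functions that vanish near collisions. The interaction then appears as a flux through small shells. This shows that one-body fluctuations obey (1), with an error *linear* in the excess energy (§§4–6). The use of a corrector is related to [9], and the modulated energy to [11].
3. That error is $O(1/N)$, whereas fluctuations have size $N^{-1/2}$. Hence every weak limit of the dynamics intertwines two irreducible Weyl representations, which determines it up to a scalar. Compactness and dispersion show that the scalar has modulus one (§§7–8).

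## 2. Preliminaries

After a dilation, assume $\operatorname{supp}V\subset\{|x|\le1\}$. We may take $N$ large. Unlabelled norms are $L^2$ norms. Implicit constants never depend on $N$, $t$ or $\Psi$.

### 2.1 Dispersion

For $g=g(t,x)$ put $|g|_r=\|g\|_{W^{2,r}}+\|\partial_tg\|_{W^{2,r}}$, a function of $t$. Call $g$ *regular* if $g\in C^1(\mathbb R;H^k)$ for all $k$ and $|g|_2+|g|_\infty$ is bounded. Let $\mathcal D$ be the real vector space of solutions of (1) with Schwartz data $u_0\perp\varphi_0$.

**Lemma 1.** The functions $\varphi$ and $u\in\mathcal D$ are regular and bounded in every $H^k$. We have $|\varphi|_\infty,|u|_\infty\in L^1(\mathbb R)$, and $|\varphi|_\infty\to0$ as $|t|\to\infty$. Also $q\partial_t\varphi\in\mathcal D$.

The maps $\tilde\varphi_t=e^{-it\Delta}\varphi_t$ and $\tilde S_t=e^{-it\Delta}S_t$ extend norm-continuously to $t\in[-\infty,\infty]$. Each $\tilde S_t$ is an isomorphism of $\varphi_0^\perp$ onto $\tilde\varphi_t^\perp$.

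*Proof.* We use the classical theorem that $H^1$ solutions of the defocusing cubic equation in $\mathbb R^3$ are global, scatter in $H^1$, and belong to $L^2_tW^{1,6}_x\subset L^2_tL^\infty_x$ [20]. Since $\frac d{dt}\|\varphi\|_{H^k}\lesssim\|\varphi\|_\infty^2\|\varphi\|_{H^k}$, all Sobolev norms are bounded. Scattering and interpolation give $\|\varphi_t\|_{W^{k,r}}\to0$ for $2<r\le\infty$.

The dispersive and Sobolev inequalities give

$$\|e^{it\Delta}F\|_{W^{k,8}}\lesssim\langle t\rangle^{-9/8}\big(\|F\|_{W^{k,8/7}}+\|F\|_{H^{k+2}}\big).\tag{2}$$

Let $y(t)=\|\varphi_t\|_{W^{k,8}}$, with $k\ge1$. For $F=\rho\varphi$, the bracket is at most $\epsilon(t)y(t)$, where $\epsilon\lesssim\|\varphi\|_{W^{k,8/3}}^2+\|\varphi\|_\infty\to0$. Duhamel's formula gives $\int_0^Ty\le C+C\int_0^T\epsilon y$, and similarly for negative times. Hence $y\in L^1$.

Now let $v$ solve $i\partial_tv=hv+\kappa(\rho v+\varphi^2\bar v)$ with Schwartz data. By Grönwall's inequality it is bounded in every $H^k$. The bracket in (2) is then integrable in time for $F=2\rho v+\varphi^2\bar v$, so $v\in L^1_tW^{k,8}_x$.

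The quantity $\operatorname{Re}\langle\varphi,v\rangle$ is conserved. When it vanishes, $qv$ solves (1). This proves the assertions about $\mathcal D$; the choice $v=\partial_t\varphi$ gives $q\partial_t\varphi\in\mathcal D$.

Finally, (1) conserves $\langle\varphi,u\rangle$ and differs from the free equation by an operator of norm $O(\|\varphi\|_\infty^2)\in L^1_t$. This gives the last two assertions. ∎

### 2.2 The scattering solution

We use the following standard facts [15, Appendix C]. The zero-energy scattering solution $f^0$ is radial, satisfies $0\le f^0\le1$, and equals $1-\mathfrak a/|x|$ for $|x|\ge1$. It minimizes $\int|\nabla f^0|^2+\frac12V|f^0|^2$ under the condition $f^0\to1$ at infinity, and the minimum is $4\pi\mathfrak a$. Thus $(-\Delta+\frac12V)f^0=0$ *weakly*, meaning against $H^1$ functions with finite potential energy.

Choose a smooth radial $0\le\zeta\le1$, equal to $1$ for $|x|\le\frac12$ and to $0$ for $|x|\ge1$. For $0<\ell\le1$ and $N\ge16/\ell$, define

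$$\omega=(1-f^0(N\cdot))\,\zeta(\cdot/\ell),\qquad f=1-\omega,\qquad w=N\omega,$$
$$\theta=1-\zeta(N\cdot/2),\qquad\sigma=N(\theta-f),\qquad W=-2N\Delta\theta,\qquad\nu=-2N\nabla\theta\cdot\nabla\omega .$$

The function $\theta$ vanishes on $\operatorname{supp}V_N$. The function $\nu$ is supported in $|x|\le2/N$, with $\|\nu\|_1\lesssim1$ and $\int\nu=\kappa$. Weakly,

$$(-\Delta+\tfrac12V_N)f=U/N,\qquad U:=\Delta\big(\mathfrak a\zeta(\cdot/\ell)/|x|\big)+4\pi\mathfrak a\delta\in C_c^\infty .\tag{3}$$

Both $k=w$ and $k=\sigma$ are supported in $|x|\le\ell$ and satisfy

$$|k|\lesssim\min(N,|x|^{-1}),\qquad\|\nabla k\|^2\lesssim N,\qquad|\nabla k|\lesssim|x|^{-2}\ \text{ for }|x|\ge1/N .$$

Hence $\|\nabla k\|_1+\||x|\nabla k\|\lesssim1$, and $\|k\|\le C\sqrt\ell$ with $C$ independent of $\ell$. Both functions differ from $\mathfrak a\zeta(\cdot/\ell)/|x|$ by $O(N^{-2})$ in $L^1$, so

$$U-\Delta k=4\pi\mathfrak a\delta+\Delta\tau_k,\qquad\|\tau_k\|_1\lesssim N^{-2}.\tag{4}$$

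The even function $e=|\nabla f|^2+\frac12V_Nf^2$ satisfies $N\int e=4\pi\mathfrak a+O(1/N)$ and $\int|x|^2e\lesssim N^{-2}$. Therefore

$$N\iint e(x-y)\rho(x)\rho(y)=4\pi\mathfrak a\int\rho^2+O(1/N).\tag{5}$$

The parameter $\ell$ is fixed in §6. Constants may depend on it unless stated otherwise.

### 2.3 Counting excitations

For a normalized symmetric $\Psi$ with density matrix $\gamma$, put

$$\alpha=\|q_1\Psi\|^2,\qquad\beta=\alpha+\frac1N,\qquad\xi=q\gamma\varphi,\qquad\chi=\langle\varphi|_1\Psi,\qquad\chi'=\langle\varphi\otimes\varphi|_{12}\Psi .$$

Here $\chi$ depends on $x_2,\dots,x_N$, and $\chi'$ on $x_3,\dots,x_N$. A product such as $g\chi$ means $g(x_1)\chi$. For a kernel $k$, write $k_x=k(x,\cdot)$ and $|k|_*=\sup_x\|k_x\|$.

For $u\perp\varphi$, let $A(u)=N^{-1}\sum_j|u\rangle\langle\varphi|_j$ act on functions $\Phi$ symmetric in $n\le N$ variables. Separating equal and unequal indices gives

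$$\langle A(u)\Phi,A(u')\Phi\rangle=\frac n{N^2}\langle u,u'\rangle\|p_1\Phi\|^2+\frac{n(n-1)}{N^2}\big\langle\langle u'\otimes\varphi|\Phi,\langle u\otimes\varphi|\Phi\big\rangle .$$

Consequently

$$\|A(u)\Phi\|^2\le\|u\|^2\big(N^{-1}\|\Phi\|^2+\|q_1\Phi\|^2\big).\tag{6}$$

For kernels with $k_x,k_x'\perp\varphi$, the same identity gives

$$\int\langle A(k_x)\chi,A(k'_x)\chi\rangle\,dx=\frac{\langle k,k'\rangle}N\,(1+O(\beta))+O\big(\|k\|_{\rm op}\|k'\|_{\rm op}\,\alpha\big).\tag{7}$$

**Lemma 2.** Let $O$ be a bounded operator on the first $n\le3$ particles. Let $\xi^{(n)}$ be the sum of the $n$ tensors obtained by replacing one factor of $\varphi^{\otimes n}$ by $\xi$. Then, up to an error at most $C\|O\|_{\rm op}\beta$ with $C$ universal,

$$\langle\Psi,O\Psi\rangle=\langle\varphi^{\otimes n},O\varphi^{\otimes n}\rangle+\langle\xi^{(n)},O\varphi^{\otimes n}\rangle+\langle\varphi^{\otimes n},O\xi^{(n)}\rangle .$$

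*Proof.* Insert $\prod_j(p_j+q_j)$ on both sides of $O$. A term with a $q$ on each side is bounded by $\|O\|_{\rm op}\alpha$. Up to adjoints, the other terms are expectations of operators $|B\rangle\langle\varphi^{\otimes n}|$ with $\|B\|\le\|O\|_{\rm op}$.

Suppose $B$ contains two $q$'s, say $B=q_1q_2B$. By symmetry we may average the label $2$ over $\{2,n+1,\dots,N\}$. Then (6) bounds the term by $C\|q_1\Psi\|\|B\|\sqrt\beta$.

If $B$ contains at most one $q$, the operator is a one-particle operator times projections $p$ on the other particles. Replacing those projections by $1$ costs $O(\|O\|_{\rm op}\alpha)$. The identity $\gamma\varphi=(1-\alpha)\varphi+\xi$ then gives the stated terms. ∎

## 3. The energy inequality

Let $v=w*\rho$, and define

$$\eta(x,y)=\varphi(x)\varphi(y)\big(w(x-y)-v(x)\big),\qquad s(x_1,\cdot)=A(\eta_{x_1})\chi .$$

Then $\eta_x\perp\varphi$. The bounds of §2.2 and Young's inequality give

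$$\|\eta\|+|\eta|_*+\|\nabla_1\eta\|_{\rm op}\lesssim1,\qquad\|\nabla_1\eta\|+|\nabla_1\eta|_*\lesssim\sqrt N .$$

For normalized symmetric $\Psi\in\mathcal Q_N$, define the remainder $r$ and its size $D$ by

$$\Psi=\varphi\chi-s+r,\qquad D=\|\nabla_1r\|^2+\beta .$$

The function $r$ is symmetric in $x_2,\dots,x_N$. By (6) and (7),

$$\|s\|+\|r\|\lesssim\sqrt\beta,\qquad\|\nabla_1\Psi\|\lesssim1+\sqrt D\lesssim\sqrt{ND}.\tag{8}$$

We often use $1/N\le\sqrt{D/N}\le D$.

**Proposition 3.** We have $N^{-1}Q_N(\Psi)-E(\varphi)-2\operatorname{Re}\langle\xi,h\varphi\rangle\ge\|\nabla_1r\|^2-C\beta$.

*Proof.* Write $V_{1k}=V_N(x_1-x_k)$, and similarly for other pair functions. By symmetry,

$$N^{-1}Q_N(\Psi)=\|\nabla_1\Psi\|^2+\tfrac12\sum_{k\ge2}\int V_{1k}|\Psi|^2 .$$

Expand $\|\nabla_1r\|^2$ and use $\int V_{1k}|\Psi-f_{1k}\varphi\,p_k\chi|^2\ge0$. All these integrals are finite. We obtain $N^{-1}Q_N(\Psi)\ge\|\nabla_1r\|^2+2\operatorname{Re}I-I'$, where

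$$I=\langle\nabla_1\Psi,\nabla_1(\varphi\chi-s)\rangle+\tfrac12\sum_k\int V_{1k}\overline\Psi f_{1k}\varphi\,p_k\chi,$$
$$I'=\|\nabla_1(\varphi\chi-s)\|^2+\tfrac12\sum_k\int V_{1k}|f_{1k}\varphi\,p_k\chi|^2 .$$

Testing (3) against $\overline\varphi\Psi$ in the variable $x_1$ gives $I=\langle\Psi,(-\Delta\varphi)\chi\rangle+\frac{N-1}N\langle\Psi,B\chi'\rangle$, with

$$B(x,y)=\big[\varphi(x)U(x-y)+2\nabla\varphi(x)\cdot\nabla w(x-y)+\Delta\varphi(x)\,w(x-y)-\Delta(\varphi v)(x)\big]\varphi(y).$$

Only the symmetric part of $B$ contributes. In that part, $\nabla w$ is multiplied by $\nabla\varphi(x)\varphi(y)-\varphi(x)\nabla\varphi(y)$, which gains a factor $|x-y|$. So the symmetric part is bounded in $L^2$.

As a distribution, $B=(U-\Delta w)(x-y)\varphi(x)\varphi(y)+\Delta_x\eta$. Lemma 2 and (4) therefore give

$$I=\langle\varphi+\xi,-\Delta\varphi\rangle+4\pi\mathfrak a\langle\varphi+2\xi,\rho\varphi\rangle+\langle\Delta\varphi\otimes\xi,\eta\rangle+O(\beta).$$

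Next, $\|\nabla_1\eta\|^2=\iint|\nabla w(x-y)|^2\rho(x)\rho(y)+O(1)$. Indeed, the cross term containing $w\nabla w=\frac12\nabla w^2$ is bounded after an integration by parts, and the others are bounded using $\|w\|+\|\nabla w\|_1\lesssim1$. By (7), (5) and Lemma 2,

$$I'=\|\nabla\varphi\|^2+2\operatorname{Re}\langle\Delta\varphi\otimes\xi,\eta\rangle+4\pi\mathfrak a\int\rho^2+O(\beta).$$

Thus $2\operatorname{Re}I-I'=E(\varphi)+2\operatorname{Re}\langle\xi,h\varphi\rangle+O(\beta)$. ∎

## 4. Collisions

### 4.1 The flux near a pair

Let $\mathbf 1_{ij}$ be the indicator of $|x_i-x_j|\le8/N$, and put $n_k=\sum_{l\ge2,\,l\ne k}\mathbf 1_{kl}$. Define

$$\mathcal C_{1k}=2N\nabla\theta(x_1-x_k)\cdot\nabla_1,\qquad[Y]=N^{3/2}\big\|\mathbf 1_{12}(1+Nn_2)^{1/2}Y\big\| .$$

**Lemma 4.** For every $Y\in L^2(\mathbb R^{3N})$,

$$\|\mathbf 1_{12}\Psi\|\lesssim N^{-1}\sqrt D,\qquad\|\mathcal C_{12}\Psi\|\lesssim N^2\sqrt D,\tag{9}$$
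$$|\langle\mathcal C_{12}\Psi-\nu_{12}p_1\Psi,Y\rangle|\lesssim\sqrt D\,[Y].\tag{10}$$

*Proof.* Hardy's inequality gives $\|\mathbf 1_{12}r\|\lesssim N^{-1}\|\nabla_1r\|$. Also $\|\mathbf 1_{12}(\varphi\chi-s)\|\lesssim N^{-3/2}$. Here we use $|\eta(x,y)|\lesssim N|\varphi(x)\varphi(y)|$ for the summand of $s$ with index $2$, and $|\eta|_*\lesssim1$ for the others. This proves the first bound.

Write

$$\nabla_1\Psi=-\nabla\omega_{12}\,\varphi\chi+\nabla_1r+r'.$$

The function $r'$ has three parts.

* The term $\nabla\omega_{12}\,\varphi\,q_2\chi$ has norm $\lesssim\sqrt{\alpha/N}$.
* The summands of $-\nabla_1s$ with index at least $3$ have total norm $\lesssim N^{-3/2}|\nabla_1\eta|_*\sqrt\beta$ on the support of $\mathbf 1_{12}$. This is (6) at fixed $x_1,x_2$.
* The remaining terms are bounded functions times $\chi$ or $p_2\chi$. They have norm $\lesssim N^{-3/2}$ on that support.

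Hence $\|\mathbf 1_{12}r'\|\lesssim\sqrt{D/N}$.

The events $\{|x_1-x_k|\le2/N,\ n_k=0\}$, for $k\ge2$, are disjoint. By symmetry, the norm of $\nabla_1r$ on each is $\lesssim\sqrt{D/N}$. On $\{n_2\ge1\}$ we use only $\|\nabla_1r\|\le\sqrt D$. Since

$$\mathcal C_{12}\Psi-\nu_{12}p_1\Psi=2N\nabla\theta_{12}\cdot(\nabla_1r+r'),$$

Cauchy–Schwarz gives (10). The same identity and $\|\nu\|\lesssim N^{3/2}$ give the second bound in (9). ∎

### 4.2 Admissible test functions

Fix a regular $g$ and put

$$m(t)=|\varphi|_\infty+|g|_\infty .$$

Until the end of §5, the symbol $\cong$ means equality up to $O(mD)$. Constants depend on $g$ only through a bound for $|g|_2+|g|_\infty$ on the time interval considered.

Call a regular function $g'$ *tame* if $|g'|_2\lesssim1$ and $|g'|_\infty\lesssim m$. Write $g'\vee\varphi=\frac12(g'\otimes\varphi+\varphi\otimes g')$. An *admissible kernel* in $d\in\{1,2\}$ variables is a tame function if $d=1$. If $d=2$, it is a kernel

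$$F=\sigma_{12}\,(g_1\vee\varphi)+\theta_{12}\,(g_2\vee\varphi),\qquad g_1,g_2\text{ tame}.$$

Such a kernel has finite potential energy, since $\sigma=-Nf$ on $\operatorname{supp}V_N$.

Let $L_0=-\sum_{i\le d}\Delta_i-i\partial_t$. Put $L=L_0$ for $d=1$, and $L=L_0+V_{12}$, in the weak sense, for $d=2$. For $\Sigma=g'\vee\varphi$ with $g'$ tame, (3) gives

$$\begin{aligned}L(\sigma\Sigma)&=(W-2U)\Sigma-2\nabla\sigma\cdot(\nabla_1-\nabla_2)\Sigma+\sigma L_0\Sigma,\\ L(\theta\Sigma)&=N^{-1}W\Sigma-2\nabla\theta\cdot(\nabla_1-\nabla_2)\Sigma+\theta L_0\Sigma .\end{aligned}\tag{11}$$

By symmetry of $\Sigma$, we have $|(\nabla_1-\nabla_2)\Sigma|\lesssim m|x_1-x_2|\,b(x_1)$, with $b$ bounded in $L^2\cap L^\infty$.

Set $F^\sharp=|F|+N^{-1}|\nabla F|$. For $d=1$, interpret $|\cdot|_*$ as the supremum norm and replace $\mathbf 1_{12}$ by $0$ in the next display. Section 2.2 and (11) give

$$|F^\sharp|_*+|(1-\mathbf 1_{12})LF|_*+N^{-3/2}|\mathbf 1_{12}LF|_*\lesssim m.\tag{12}$$

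The same expression with $L^2$ norms is $O(1)$. For $d=2$ we also have

$$\big|\mathbf 1_{\{|x_1-x_2|\le16/N\}}F^\sharp\big|_*\lesssim\frac m{\sqrt N},\qquad F^\sharp\lesssim m\Big(1+\frac1{|x_1-x_2|}\Big)\ \text{ if }|x_1-x_2|\ge\frac1N .\tag{13}$$

Write $y=(x_1,\dots,x_d)$ and $Z=(x_{d+1},\dots,x_N)$. Define

$$\Theta=\prod_{i\le d<k}\theta_{ik},\qquad\Psi_F=\int\overline F\,\Psi\,dy,\qquad\Psi^F=\int\overline F\,\Theta\Psi\,dy .$$

For $\Gamma=\Gamma(Z)$, put

$$\mathcal R(F,\Gamma)=\langle\Psi,(LF)\Gamma\rangle+d\,\langle\mathcal C_{1,d+1}\Psi,F\Gamma\rangle .$$

By (9) and (12), for any kernel $K$,

$$|\langle\mathcal C_{1,d+1}\Psi,K\Gamma\rangle|\lesssim\sqrt{ND}\,|K|_*\|\Gamma\|,\qquad|\mathcal R(F,\Gamma)|\lesssim\sqrt{ND}\,\|\Gamma\| .\tag{14}$$

**Lemma 5.** Let $\Psi=\Psi_t$ solve the Schrödinger equation with data in the domain of $H_N$. For admissible $F,G$ in $d$ variables, $\|\Psi^F-\Psi_F\|\lesssim m/N$, and

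$$\frac d{dt}\langle\Psi^F,\Psi^G\rangle\cong i\,\mathcal R(F,\Psi_G)-i\,\overline{\mathcal R(G,\Psi_F)} .$$

*Proof.* For fixed $Z$, the balls of radius $2/N$ about its points have total volume $O(N^{-2})$. Hence, for symmetric $K$,

$$\|(1-\Theta)K\|_{L^2(dy)}\lesssim N^{-1}|K|_* .\tag{15}$$

This proves the first claim.

Put $\Gamma=\Psi^G$. In this proof, $n_k$ counts only neighbours with labels greater than $d$. We have $|\Gamma(Z)|\lesssim\|\Psi(\cdot,Z)\|$. By (8) and (9),

$$\|\sqrt{n_k}\,\Gamma\|\lesssim\sqrt{D/N},\qquad\|\nabla_k\Gamma\|\lesssim\|\nabla_k\Psi\|+N\|\mathbf 1_{1k}\Psi\|\lesssim\sqrt{ND}.\tag{16}$$

The function $F\Theta\Gamma$ belongs to $\mathcal Q_N$, because $\Theta$ vanishes wherever a particle of $y$ interacts with a particle of $Z$. Let $Q_Z$ be the energy form of the particles in $Z$. Testing the Schrödinger equation against $F\Theta\Gamma$ and applying the Leibniz rule gives

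$$\begin{aligned}-i\langle\partial_t\Psi^F,\Gamma\rangle={}&Q_Z(\Psi^F,\Gamma)+\langle\Psi,\Theta(LF)\Gamma\rangle\\&-\langle\Psi,(F\Delta\Theta+2\nabla_yF\cdot\nabla_y\Theta)\Gamma\rangle-2\langle\Psi,F\nabla_Z\Theta\cdot\nabla_Z\Gamma\rangle,\end{aligned}\tag{17}$$

where $\Delta$ acts on all variables. The first term cancels against its counterpart from $\langle\Psi^F,\partial_t\Psi^G\rangle$.

*Second term.* By (15), (12) and (9), removing $\Theta$ costs at most $CmN^{-1}(1+N^{3/2}\|\mathbf 1_{12}\Psi\|)\lesssim mD$.

*Fourth term.* It is bounded by

$$C\sum_{k>d}N\,\|\mathbf 1_{1k}\Psi\|\;mN^{-3/2}\,\|\nabla_k\Gamma\|\lesssim mD .$$

*Third term.* We replace $F\Delta\Theta+2\nabla_yF\cdot\nabla_y\Theta$ by $2\sum_{i\le d<k}\operatorname{div}_i(F\nabla\theta_{ik})$. After an integration by parts, the replacement contributes

$$d\,\frac{N-d}N\langle\mathcal C_{1,d+1}\Psi,F\Gamma\rangle\cong d\,\langle\mathcal C_{1,d+1}\Psi,F\Gamma\rangle .$$

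To estimate the replacement error, note that $|\nabla\theta|^2\lesssim N^2(1-\theta)$, since $\zeta$ is nonnegative with bounded second derivatives. Also $\sum_l(1-b_l)\prod_{j\ne l}b_j\le1$ for numbers $b_l\in[0,1]$. Thus, when $|x_1-x_k|\le2/N$, Cauchy–Schwarz gives

$$\sum_{l\ne k}|\nabla\theta_{1l}|\prod_{j\ne k,l}\theta_{1j}\lesssim N\sqrt{n_k}.$$

It follows that the error associated with the pair $(1,k)$ is pointwise at most

$$CN^2F^\sharp\,\mathbf 1_{\{|x_1-x_k|\le2/N\}}\big(\sqrt{n_k}+J_1+J_2\big).$$

The last two terms occur only when $d=2$. Here $J_1$ indicates that $n_k=0$ and $|x_2-x_k|\le2/N$. Similarly, $J_2$ indicates that $n_k=0$ and $|x_2-x_l|\le2/N$ for some $l\ge3$, $l\ne k$. There are $O(N)$ pairs, all equivalent by symmetry. We estimate the three contributions separately.

* By (9) and (16), the term $\sqrt{n_k}$ contributes at most
$$CN^3\cdot N^{-1}\sqrt D\cdot mN^{-3/2}\sqrt{D/N}=CmD .$$

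* On $J_1$, particle $2$ is the only particle other than $1$ within distance $8/N$ of particle $k$. Such events are disjoint for different choices of that particle. Hence $\|\mathbf 1_{1k}J_1\Psi\|\lesssim N^{-3/2}\sqrt D$. By (13), the contribution is at most
$$CN^3\cdot N^{-3/2}\sqrt D\cdot mN^{-2}\lesssim mD .$$

* On $J_2$ we have $|x_1-x_2|\ge\frac12|x_k-x_l|\ge4/N$. By (13), Hardy's inequality and (16), the contribution is at most
$$CN^2\sqrt D\;mN^{-3}\Big(\sum_{l\ne k}\big\|(1+|x_k-x_l|^{-1})\Gamma\big\|^2\Big)^{1/2}\lesssim mD .$$

So the right side of (17) is $Q_Z(\Psi^F,\Gamma)+\mathcal R(F,\Gamma)+O(mD)$. By (14) we may replace $\Gamma$ by $\Psi_G$ in $\mathcal R$. Exchanging $F$ and $G$ treats the other half of the derivative. ∎

## 5. The linearized equation

**Proposition 6.** Let $\Psi_t$ be as in Lemma 5. Suppose that $g=\varphi$, or that $g$ is regular with $g_t\perp\varphi_t$ for all $t$. There is a function $R_g(t)$ satisfying

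$$|R_g|\le m\big(C_1\sqrt\ell\,\beta+C/N\big),\qquad C_1\text{ independent of }\ell,\tag{18}$$

such that, in the two cases respectively,

$$\frac d{dt}(\alpha+R_\varphi)\cong0,\tag{19}$$
$$\frac d{dt}\big(\langle\xi,g\rangle+R_g\big)\cong i\langle\xi,(h+\kappa\rho-i\partial_t)g\rangle+i\kappa\langle\varphi^2\bar\xi,g\rangle .\tag{20}$$

*Proof.* Estimate (10) is sufficient whenever $[Y]\lesssim m\sqrt D$. It is insufficient when both colliding particles are tested against the condensate. We first build a corrector for that term.

**Step 1: the corrector.** Put $\Sigma=g\vee\varphi$ and $F_\perp=q_1q_2(\sigma\Sigma)$. Then $F_\perp=\sigma\Sigma+g'\vee\varphi$, where

$$g'=\langle\varphi,b\rangle\varphi-2b,\qquad b=\tfrac12\big(g\,(\sigma*\rho)+\varphi\,(\sigma*(g\bar\varphi))\big).$$

In particular $|g'|_2+|g'|_\infty\lesssim m$. Take the admissible kernels

$$F=\sigma\Sigma+\theta\,(g'\vee\varphi),\qquad G=\theta\,(\varphi\otimes\varphi).$$

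We claim that

$$\frac d{dt}\langle\Psi^F,\Psi^G\rangle\cong i\mathcal J,\qquad\mathcal J:=\langle\Psi,W\Sigma\,\chi'\rangle-\kappa\langle\varphi+2\xi,\rho g\rangle .\tag{21}$$

The differences $F-F_\perp$ and $G-\varphi\otimes\varphi$ are $O(mN^{-3/2})$ in both $\|\cdot\|$ and $|\cdot|_*$. For $\Sigma'=g'\vee\varphi$ or $\varphi\otimes\varphi$, the difference $L(\theta\Sigma')-L_0\Sigma'$ has norm $O(m\sqrt N)$ and is supported where $\mathbf 1_{12}=1$. Thus (9) and (14) give

$$\mathcal R(G,\Psi_F)\cong-\kappa\langle\Psi,(\rho_1+\rho_2)\varphi^{\otimes2}\Psi_{F_\perp}\rangle+2\langle\mathcal C_{13}\Psi,\varphi^{\otimes2}\Psi_{F_\perp}\rangle,\tag{22}$$
$$\mathcal R(F,\Psi_G)\cong\langle\Psi,(L(\sigma\Sigma)+L_0(g'\vee\varphi))\chi'\rangle+2\langle\mathcal C_{13}\Psi,F_\perp\chi'\rangle .\tag{23}$$

Consider (22). We have $\|\Psi_{F_\perp}\|\lesssim\sqrt\alpha$ and $\|\mathbf 1_{34}\Psi_{F_\perp}\|\lesssim N^{-1}\sqrt D$. After exchanging labels $2$ and $3$, the test function $Y=\varphi^{\otimes2}\Psi_{F_\perp}$ therefore has $[Y]\lesssim m\sqrt D$. By (10), we may replace $\mathcal C_{13}$ by $\nu_{13}p_1$. Both terms are then expectations of operators of norm $O(m)$ with $q_1q_2$ on the right. Lemma 2 gives $\mathcal R(G,\Psi_F)\cong0$.

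For (23), symmetry gives $\langle\mathcal C_{13}\Psi,F_\perp\chi'\rangle=\langle\mathcal C_{12}\Psi,Y\rangle$, where now

$$Y=\frac1{N-2}\sum_{j\ge3}|F_\perp(x_1,\cdot)\rangle\langle\varphi|_j\,\chi .$$

By (6), $\|\mathbf 1_{12}Y\|\lesssim mN^{-3/2}\sqrt\beta$. Separating $j\ge4$ from $j=3$ and using (13), we also get

$$\|\mathbf 1_{12}\mathbf 1_{23}Y\|\lesssim mN^{-3/2}\big(\|\mathbf 1_{23}\chi\|+N^{-3/2}\big)\lesssim mN^{-5/2}\sqrt D .$$

Hence $[Y]\lesssim m\sqrt D$. By (10) and Lemma 2,

$$\langle\mathcal C_{13}\Psi,F_\perp\chi'\rangle\cong\langle\nu_{13}p_1\Psi,F_\perp\chi'\rangle\cong\kappa\langle\varphi\otimes\xi,\rho_1F_\perp\rangle\cong\kappa\langle\Psi,\rho_1F_\perp\chi'\rangle .$$

Here the operator $p_1\nu_{13}|F_\perp\rangle\langle\varphi^{\otimes2}|$ has norm $\lesssim\|\nu\|_1\|\varphi\|_\infty|F_\perp|_*\lesssim m$, and $\nu*\rho=\kappa\rho+O(m/N)$.

We conclude that $\mathcal R(F,\Psi_G)\cong\langle\Psi,(W\Sigma+B)\chi'\rangle$, with

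$$B=L(\sigma\Sigma)-W\Sigma+L_0(g'\vee\varphi)+\kappa(\rho_1+\rho_2)F_\perp .$$

By (11), $B$ is symmetric and $\|B\|\lesssim m$. As a distribution,

$$B=(h_1+h_2-i\partial_t)F_\perp-2(U-\Delta\sigma)\Sigma .$$

The operator $h-i\partial_t$ commutes with $q$, so the first term is orthogonal to $\varphi$ in each variable. By (4),

$$\int B(x,y)\bar\varphi(y)\,dy=-\kappa\rho g+O_{L^2}(mN^{-2}).$$

Lemma 2 gives $\mathcal R(F,\Psi_G)\cong\mathcal J$, and Lemma 5 proves (21).

The corrector itself is small. Indeed, $\langle\Psi^F,\Psi^G\rangle=\langle\Psi,F_\perp\chi'\rangle+O(m/N)$, and Lemma 2 bounds the first term by $C\|\sigma\Sigma\|\beta$. So the corrector satisfies the bound (18).

**Step 2: one-body observables.** Split $\chi=p_2\chi+q_2\chi$. Integration by parts and symmetry give

$$\langle\mathcal C_{12}\Psi,g\,p_2\chi\rangle\cong\langle\Psi,W\Sigma\chi'\rangle,$$

because the term containing $\nabla g$ is at most $Cm\sqrt N\|\mathbf 1_{12}\Psi\|$.

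Next, $[g\,q_2\chi]\lesssim m\sqrt D$ by (9). Hence (10) and Lemma 2 give

$$\langle\mathcal C_{12}\Psi,g\,q_2\chi\rangle\cong\langle\chi,(\nu*(\bar\varphi g))(x_2)\,q_2\chi\rangle\cong\kappa\langle\varphi^2\bar\xi,g\rangle .$$

Since $\langle\varphi,g\rangle$ is constant, $\langle\varphi,Lg\rangle=-\kappa\langle\varphi,\rho g\rangle$. Also $\langle\Psi,(Lg)\chi\rangle=\langle(1-\alpha)\varphi+\xi,Lg\rangle$. Adding the terms,

$$\mathcal R(g,\chi)\cong\mathcal J+\langle\xi,(h+\kappa\rho-i\partial_t)g\rangle+\kappa\langle\varphi^2\bar\xi,g\rangle .\tag{24}$$

If $g=\varphi$, the last two terms have a real sum. Lemma 5 then gives $\frac d{dt}\|\Psi^\varphi\|^2\cong2\operatorname{Re}(i\mathcal J)$. So (19) holds if we define $R_\varphi$ by

$$\alpha+R_\varphi=1-\|\Psi^\varphi\|^2+2\operatorname{Re}\langle\Psi^F,\Psi^G\rangle .$$

If $g\perp\varphi$, then $[\varphi\Psi_g]\lesssim m\sqrt D$. Using $L\varphi=-\kappa\rho\varphi$, (10) and Lemma 2,

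$$\mathcal R(\varphi,\Psi_g)\cong\langle g,\xi\rangle\int\rho\,(\nu*\rho-\kappa\rho)\cong0 .$$

Lemma 5, (21) and (24) give (20) if we define $R_g$ by

$$\langle\xi,g\rangle+R_g=\langle\Psi^g,\Psi^\varphi\rangle-\langle\Psi^F,\Psi^G\rangle .$$

In both cases, (18) follows from Step 1 and the first claim of Lemma 5. ∎

The time-integrated estimates extend to all symmetric data in $\mathcal Q_N$, because every quantity in them is continuous in the form norm.

## 6. Proof of Theorem A

Fix $\ell$ so that $C_1\sqrt\ell\,\sup_tm\le\frac12$ for $g=\varphi$. By Proposition 3, we can choose $C_0$ so that

$$\mathcal E_t(\Psi):=N^{-1}Q_N(\Psi)-E(\varphi_t)-2\operatorname{Re}\langle\xi,h\varphi_t\rangle+C_0\beta\ \ge\ D .$$

Extended homogeneously, $\mathcal E_t$ is a nonnegative quadratic form on the symmetric functions in $\mathcal Q_N$.

**Proposition 7.** For all $t,\tau\in\mathbb R$ and $u\in\mathcal D$,

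$$\mathcal E_t(\Psi_t)\le C\,\mathcal E_\tau(\Psi_\tau),\tag{25}$$
$$\big|\operatorname{Im}\langle\xi_t,u_t\rangle-\operatorname{Im}\langle\xi_\tau,u_\tau\rangle\big|\le C_u\,\mathcal E_\tau(\Psi_\tau).\tag{26}$$

*Proof.* All integrals below are over the interval between $\tau$ and $t$. By (18), (19) and the choice of $\ell$,

$$\beta_t\lesssim\beta_\tau+\int mD .$$

For $g=u\in\mathcal D$, the right side of (20) equals $i\kappa\big(\langle\varphi^2\bar\xi,u\rangle-\langle\xi,\varphi^2\bar u\rangle\big)$, which is real. Hence the left side of (26) is $\lesssim\beta_t+\beta_\tau+\int mD$.

Choose $u=q\partial_t\varphi$, so that $-\operatorname{Re}\langle\xi,h\varphi\rangle=\operatorname{Im}\langle\xi,u\rangle$. Both $Q_N$ and $E$ are conserved. Therefore

$$\mathcal E_t(\Psi_t)\lesssim\mathcal E_\tau(\Psi_\tau)+\int\big(|\varphi|_\infty+|q\partial_t\varphi|_\infty\big)\,\mathcal E_{t'}(\Psi_{t'})\,dt' .$$

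The weight is integrable by Lemma 1. Grönwall's inequality proves (25), and (26) follows. ∎

Both $\alpha$ and $\|\xi\|$ are at most $\|\gamma-p\|_{\rm op}$. Thus $\alpha_t\le C\mathcal E_0(\Psi_0)$ proves Theorem A for large $N$. The remaining values of $N$ are covered by enlarging $C$. ∎

## 7. States with bounded excess energy

**Lemma 8.** Let $\psi$ range over a bounded set of $L^2$-normalized functions in $H^4$. Let $\lambda>0$ be sufficiently small, let $N\ge16/\lambda$, and put $\varepsilon=\lambda\|\psi\|_\infty^2$. There is a normalized symmetric $\Xi\in\mathcal Q_N$ with $\langle\psi^{\otimes N},\Xi\rangle\ge0$ such that

$$(q_\psi\gamma_\Xi q_\psi)(x,x)\le\frac{C\varepsilon}N|\psi(x)|^2,\qquad\big\|\gamma_\Xi-|\psi\rangle\langle\psi|\big\|_{\rm op}\le\frac CN,\qquad\frac{Q_N(\Xi)}N\le E(\psi)+\frac{C_\lambda}N .$$

Here $q_\psi=1-|\psi\rangle\langle\psi|$, and $C$ is independent of $\lambda$.

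*Proof.* In this proof $\rho=|\psi|^2$, and $\omega,f,e$ are defined with $\lambda$ in place of $\ell$. Put $v=N\omega*\rho$. Then

$$0\le v\lesssim\varepsilon,\qquad\omega^2*\rho\lesssim\varepsilon N^{-2}.$$

Consider the Jastrow functions

$$\Xi_n=\prod_{j\le n}\psi(x_j)\exp(v(x_j))\prod_{i<j\le n}f_{ij},\qquad\Xi=\Xi_N/\|\Xi_N\| .$$

For $n\in\{N-2,N-1\}$, let $\mathbb E_n$ denote expectation for the probability density proportional to $|\Xi_n|^2$.

**Step 1: correlation functions.** Define

$$J(x)=\exp(v(x))\prod_kf(x-x_k),\qquad y(x)=\sum_k\big(\omega(x-x_k)-\omega*\rho(x)\big).$$

Here $k$ runs over all $n$ particles, or over all but one. We have $0\le J\le C$ and $y\ge-C$. The inequality $|\prod(1-b_k)-\exp(-\sum b_k)|\le\sum b_k^2$, valid for $b_k\in[0,1]$, gives

$$|J-1|^2+|J-1+y|\lesssim Y:=y^2+\sum_k\omega(\cdot-x_k)^2+\frac\varepsilon N .\tag{27}$$

Also $\int\rho J^2\ge1-C\varepsilon\ge\frac12$. Given the other particles, $x_1$ has density $\rho P$, where $P=J^2/\int\rho J^2\le C$.

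For real $b$ with $\int b\rho=0$ and $\int b^2\rho=1$, put $S_b=\sum_{k\le n}b(x_k)$. Let

$$M_2=\sup_bN^{-1}\mathbb E_nS_b^2,\qquad M_1=\sup_b|\mathbb E_nS_b| .$$

Both are finite, and $\mathbb E_nY(x)\lesssim\varepsilon(M_2+1)/N$. By symmetry and conditioning,

$$\mathbb E_nS_b^2=n\,\mathbb E_nb(x_1)^2+n\,\mathbb E_n\Big[\int b\rho\,(P-1)\ \sum_{k\ge2}b(x_k)\Big].$$

Cauchy–Schwarz and (27) give $M_2\lesssim1+\sqrt\varepsilon\,(M_2+1)$. For small $\lambda$, it follows that $M_2\lesssim1$ and $\mathbb E_nY\lesssim\varepsilon/N$.

Next, $P-1=-2y+2\int\rho y+O(Y+\int\rho Y)$, while $|\mathbb E_ny(x)|\lesssim M_1\sqrt\varepsilon/N$. Since $\mathbb E_nS_b=n\int b\rho\,\mathbb E_n(P-1)$, we obtain $M_1\lesssim\sqrt\varepsilon M_1+\varepsilon$. Hence $M_1\lesssim\varepsilon$, and uniformly in $x$,

$$\mathbb E_n|J(x)-1|^2+|\mathbb E_nJ(x)-1|\lesssim\varepsilon/N .\tag{28}$$

In particular, any product of at most four values of $J$ has expectation $1+O(1/N)$. The first two claims now follow from

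$$\gamma_\Xi(x,x')=\frac{\psi(x)\overline{\psi(x')}\,\mathbb E_{N-1}[J(x)J(x')]}{\int\rho\,\mathbb E_{N-1}J^2},\qquad(q_\psi\gamma_\Xi q_\psi)(x,x)=\frac{\rho(x)\,\mathbb E_{N-1}|J(x)-\int\rho J|^2}{\int\rho\,\mathbb E_{N-1}J^2}.$$

**Step 2: energy.** Let $F(x)=\prod_{k\ge2}f(x-x_k)$, and let $F_k$ omit the $k$-th factor. By (3), $\Delta f^2=2e-2fU/N$. So $e'=e-\frac14\Delta f^2$ has $L^1$ norm $O(1/N)$. The product rule gives the Jackson–Feenberg identity [21]:

$$|\nabla F|^2+\tfrac12\sum_kV_N(\cdot-x_k)F^2=\tfrac14\Delta F^2+\sum_ke'(\cdot-x_k)F_k^2 .$$

For $u=\psi\exp(v)$, integration by parts therefore shows that the one-particle energy of $uF$ is

$$\int\big(|\nabla u|^2-\tfrac14\Delta|u|^2\big)F^2+\sum_k\int|u|^2e'(\cdot-x_k)F_k^2 .$$

Moreover, $|\nabla u|^2-\frac14\Delta|u|^2=\exp(2v)\big(|\nabla\psi|^2-\frac14\Delta\rho-\frac12\rho\Delta v\big)$. Integrate over the other particles. Using (28) with $n=N-1$ for the first term and $n=N-2$ for the second,

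$$\frac{Q_N(\Xi)}N=\int|\nabla\psi|^2-\frac12\int\rho\Delta v+N\iint e'(x-x')\rho(x)\rho(x')+O_\lambda(1/N).$$

Finally, $e'=e+\frac12\Delta\omega-\frac14\Delta\omega^2$. The term $\frac12\Delta\omega$ cancels the term containing $\Delta v$. The term $\Delta\omega^2$ contributes $O(N\|\omega\|^2)=O(1/N)$. Now apply (5). ∎

For $v\in\mathcal D$, put

$$\psi^v_t=\frac{\varphi_t+N^{-1/2}v_t}{\|\varphi_t+N^{-1/2}v_t\|},\qquad\Lambda^v_t=(\psi^v_t)^{\otimes N},$$

and let $\Xi^v_t$ be the state of Lemma 8 built on $\psi^v_t$. Relative to $\varphi_t$, this state has $\alpha=O(1/N)$ and $\xi=N^{-1/2}v_t+O(1/N)$. Also

$$E(\psi_t^v)=E(\varphi_t)+2N^{-1/2}\operatorname{Re}\langle v_t,h\varphi_t\rangle+O(1/N).$$

The terms of order $N^{-1/2}$ cancel in $\mathcal E_t$. Hence, uniformly in $t$,

$$\mathcal E_t(\Xi^v_t)\le C_{v,\lambda}/N .\tag{29}$$

Write $\mathcal N_\psi=\sum_j(q_\psi)_j$. For $\psi=\psi^v_t$ we have $\mathcal N_{\varphi_t}+1\lesssim\mathcal N_\psi+1$ and $\langle\Xi_t^v,\mathcal N_\psi\Xi_t^v\rangle\lesssim\lambda$. Since $\langle\Lambda^v_t,\Xi^v_t\rangle\ge0$, it follows that

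$$\big\|(\mathcal N_{\varphi_t}+1)^{1/2}(\Xi^v_t-\Lambda^v_t)\big\|\le C_v\sqrt\lambda .\tag{30}$$

**Optimality in Theorem A.** Let $\mathfrak a>0$ and $\Psi_0=\Xi_0^0$. Suppose that $N\alpha_t\to0$ along a subsequence, for some fixed $t$. Let $P$ project onto a ball of frequencies in $x_1$. Since $s=r-q_1\Psi$, estimates (7), (25) and (29) bound $\limsup\|P\nabla_1\eta\|$ independently of $P$. But $\eta$ converges in $L^2$ to a kernel with singularity $\mathfrak a\varphi(x)\varphi(y)/|x-y|$, whose $x$-gradient is not in $L^2$. This is a contradiction. Thus $\liminf N\alpha_t>0$ for every $t$.

## 8. Proof of Theorem B

### 8.1 Compactness on bounded time intervals

**Lemma 9.** Fix $\lambda$, let $\Psi_t=e^{-itH_N}\Xi_0^0$, and let $I\ni0$ be a compact interval. The vectors $U_{N,t}\Psi_t$, for large $N$ and $t\in I$, form a relatively compact subset of $\mathfrak F$.

*Proof.* By (25) and (29), $D\lesssim1/N$. The one-particle density matrix of $U_{N,t}\Psi_t$ is $Nq\gamma q$, which has bounded trace.

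It suffices to show that these matrices are tight in frequency and in position. They are then concentrated, up to arbitrarily small trace, on a fixed finite-dimensional subspace. Together with the bound on $\langle\mathcal N\rangle$, this places the vectors arbitrarily close to a fixed finite-dimensional subspace of $\mathfrak F$.

*Frequency.* Let $P$ project onto frequencies larger than $R$ in $x_1$. By (6),

$$N\|Pq_1\Psi\|^2\lesssim NR^{-2}\|\nabla_1r\|^2+N\beta\|P\eta\|^2 .$$

The kernels $\eta$ form a relatively compact subset of $L^2$, since $w$ converges in $L^2$ as $N\to\infty$. So the right side tends to zero uniformly as $R\to\infty$.

*Position.* Let $z=1-\zeta(\cdot/R)$, $j=i[-\Delta,z]$ and $g=qz\varphi$. Then

$$\operatorname{tr}(zq\gamma q)=\operatorname{tr}(z\gamma)-2\operatorname{Re}\langle\xi,g\rangle-(1-\alpha)\langle\varphi,z\varphi\rangle .$$

Multiplication by $z(x_1)$ preserves $\mathcal Q_N$, so $\frac d{dt}\operatorname{tr}(z\gamma)=\langle\Psi,j_1\Psi\rangle$. Similarly, $\frac d{dt}\langle\varphi,z\varphi\rangle=\langle\varphi,j\varphi\rangle$.

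We have $(h-i\partial_t)g=-iqj\varphi$, and $g$ is a real function times $\varphi$. Hence the real part of the right side of (20) is $\operatorname{Re}\langle\xi,j\varphi\rangle$. Moreover, $\sup_I(|g|_2+|g|_\infty)\to0$ as $R\to\infty$. Apply Proposition 6 to $g$ divided by this supremum, and use Lemma 8 at time zero. We obtain, uniformly in $N$ and $t\in I$,

$$N\operatorname{tr}(zq\gamma q)(t)=N\int_0^t\langle q_1\Psi,j_1q_1\Psi\rangle\,dt'+o_{R\to\infty}(1).$$

Insert $q_1\Psi=r-s$. The terms containing $r$ are $O(D/R)$, since $\|j_1r\|\lesssim\sqrt D/R$.

Because $\eta$ is $\varphi\otimes\varphi$ times a real function,

$$\langle\eta,j_1\eta\rangle=2\iint\nabla z\cdot\operatorname{Im}(\bar\eta\nabla_1\eta)=O(1/R).$$

Also $\|j_1\eta\|_{\rm op}\lesssim1/R$. So (7) gives $\langle s,j_1s\rangle=O(\beta/R)$, which proves tightness in position. ∎

### 8.2 Identifying the limit

Let $\mathbb V_t$ act on $\mathfrak F$ as $e^{-it\Delta}$ in every variable. Put $\tilde U_{N,t}=\mathbb V_tU_{N,t}$ and $\tilde u_t=\tilde S_tu_0$. Let $\tilde{\mathfrak F}_t$ be the Fock space over $\tilde\varphi_t^\perp$. Define the contractions

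$$T_N(t)=\tilde U_{N,t}\,e^{-itH_N}\,\Pi\,U_{N,0}^*:\ \mathfrak F_0\to\mathfrak F .$$

**Proposition 10.** Let $N_n\to\infty$, and let real times $t_n$ converge to $t_*\in[-\infty,\infty]$. A subsequence of $T_{N_n}(t_n)$ converges strongly to a unitary $T:\mathfrak F_0\to\tilde{\mathfrak F}_{t_*}$ satisfying

$$T\,\mathbf W(u)=\mathbf W(\tilde S_{t_*}u)\,T\qquad(u\perp\varphi_0).\tag{31}$$

*Proof.* Pass to a subsequence with a weak operator limit $T$. Its range lies in $\tilde{\mathfrak F}_{t_*}$, since the projections onto $\tilde{\mathfrak F}_{t_n}$ converge strongly.

**Step 1: the intertwining relation.** For $u\in\mathcal D$, define

$$X_N(u_t)=\frac i{\sqrt N}\sum_j\big(|\varphi_t\rangle\langle u_t|-|u_t\rangle\langle\varphi_t|\big)_j,\qquad X(u_t)=i\big(a(u_t)-a^*(u_t)\big).$$

Then $e^{iX(u_t)}=\mathbf W(u_t)$ and $\langle\Psi,X_N(u_t)\Psi\rangle=2\sqrt N\operatorname{Im}\langle\xi,u_t\rangle$. The map $U_{N,t}$ transforms $X_N(u_t)$ into

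$$i\Big(\sqrt{1-\mathcal N/N}\,a(u_t)-a^*(u_t)\sqrt{1-\mathcal N/N}\Big).\tag{32}$$

Inequality (26) bounds a Hermitian form by a nonnegative quadratic form. Polarizing it and using (25), we get for any two solutions $\Psi,\Psi'$

$$\big|\langle\Psi'_t,X_N(u_t)\Psi_t\rangle-\langle\Psi'_0,X_N(u_0)\Psi_0\rangle\big|\lesssim\sqrt N\,\mathcal E_t(\Psi'_t)^{1/2}\,\mathcal E_0(\Psi_0)^{1/2}.$$

For $v,v'\in\mathcal D$, choose $\Psi_0=\Xi_0^v$ and $\Psi_t'=\Xi_t^{v'}$. By (29), (30) and (32), uniformly in $t$,

$$\big|\langle X_N(u_t)\Lambda_t^{v'},e^{-itH_N}\Pi\Lambda_0^v\rangle-\langle\Lambda_t^{v'},e^{-itH_N}\Pi X_N(u_0)\Lambda_0^v\rangle\big|\le C\sqrt\lambda+\frac{C_\lambda}{\sqrt N}.$$

The left side does not depend on $\lambda$, so it tends to zero as $N\to\infty$.

The $k$-particle component of $\tilde U_{N,t}\Lambda_t^v$ is

$$(1+\|v_t\|^2/N)^{-N/2}\binom Nk^{1/2}N^{-k/2}\,\tilde v_t^{\otimes k}.$$

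Along $(N_n,t_n)$, these vectors converge to $\mathbf W(\tilde v_{t_*})\Omega$ in the graph norm of $\mathcal N^{1/2}$. The same holds at time zero. Therefore

$$\langle X(\tilde u_{t_*})\Phi',T\Phi\rangle=\langle\Phi',TX(u_0)\Phi\rangle$$

for $\Phi$ in the span of the vectors $\mathbf W(v_0)\Omega$, and $\Phi'$ in the span of the vectors $\mathbf W(\tilde v'_{t_*})\Omega$.

These spans are dense by Lemma 1. They are invariant under the groups generated by the respective field operators, so they are cores. Hence $TX(u_0)\subset X(\tilde u_{t_*})T$. This gives (31) for Schwartz $u$, and then for all $u\perp\varphi_0$ by continuity.

The Fock representation of the Weyl operators is irreducible, so $T^*T$ and $TT^*$ are scalars. Thus $T$ is unitary if $\|T\|=1$. Contractions that converge weakly to an isometry converge strongly. It remains only to prove $\|T\|=1$.

**Step 2: finite $t_*$.** Let $\Phi_n=U_{N_n,0}\Xi_0^0$. By Lemma 9, along a subsequence both $\Phi_n$ and $T_{N_n}(t_n)\Phi_n$ converge to unit vectors. The second limit is the image of the first under $T$. So $\|T\|=1$.

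**Step 3: infinite $t_*$.** We treat $t_*=+\infty$; the other sign is identical. Fix $\lambda$ and a large time $\tau$. Consider the solution with $\Psi_\tau=\Xi_\tau^0$. By (25) and (29), $D\lesssim1/N$ at all times, uniformly in $\tau$. Lemma 8, (18) and (19) give

$$\sup_{t\ge\tau}N\alpha_t\lesssim\sup_{t\ge\tau}|\varphi|_\infty+\int_\tau^\infty|\varphi|_\infty\,dt=:\epsilon(\tau),$$

and $\epsilon(\tau)\to0$ by Lemma 1. Thus, for $t\ge\tau$, the unit vector $\tilde U_{N,t}\Psi_t$ is within $C\sqrt{\epsilon(\tau)}$ of a unit multiple of $\Omega$.

Set

$$T'_n=\tilde U_{N_n,t_n}\,e^{-i(t_n-\tau)H_{N_n}}\,\Pi\,\tilde U_{N_n,\tau}^* .$$

Then $|\langle\Omega,T_n'\Omega\rangle|\ge1-C\sqrt{\epsilon(\tau)}$ for large $n$, and $T_{N_n}(t_n)=T_n'\,T_{N_n}(\tau)$.

Along a further subsequence, $T_n'$ converges weakly to some $T'$. By Step 2, we may also assume that $T_{N_n}(\tau)$ converges strongly to a unitary $T''$ onto $\tilde{\mathfrak F}_\tau$. Hence $T=T'T''$, and

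$$\|T\|\ge\|T'\Omega\|\ge1-C\sqrt{\epsilon(\tau)} .$$

Let $\tau\to\infty$. ∎

### 8.3 Conclusion

Apply Proposition 10 with $t_n=t$, and call the resulting unitary $\tilde{\mathbb U}_t$. Then $\mathbb U_t=\mathbb V_t^{-1}\tilde{\mathbb U}_t$ has the required intertwining property. It is unique up to a phase by irreducibility. Choose $\vartheta_N(t)$ so that

$$\langle e^{i\vartheta_N(t)}\tilde{\mathbb U}_t\Omega,\,T_N(t)\Omega\rangle\ge0 .$$

Since the $T_N(t)$ are contractions, it suffices to prove that, for each fixed $\Phi\in\mathfrak F_0$,

$$\sup_t\big\|T_N(t)\Phi-e^{i\vartheta_N(t)}\tilde{\mathbb U}_t\Phi\big\|\to0 .$$

Suppose that this norm stays bounded away from zero along a sequence $(N_n,t_n)$. Passing to a subsequence, $t_n\to t_*\in[-\infty,\infty]$, and $T_{N_n}(t_n)$ converges strongly to a unitary $T$ satisfying (31).

Each $\tilde{\mathbb U}_{t_n}$ is a strong limit of operators $T_M(t_n)$ along a sequence $M\to\infty$. By a diagonal choice, there are $M_n\to\infty$ such that $T_{M_n}(t_n)-\tilde{\mathbb U}_{t_n}\to0$ strongly. Apply Proposition 10 to $(M_n,t_n)$. Along a further subsequence, $e^{i\vartheta_{N_n}(t_n)}\tilde{\mathbb U}_{t_n}$ then converges strongly to a unitary $\hat T$ that also satisfies (31).

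Irreducibility gives $T=c\hat T$ with $|c|=1$. The choice of $\vartheta_N$ forces $c=1$. This contradicts the choice of $(N_n,t_n)$ and proves Theorem B. ∎
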